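\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\lz}{\langle\zeta\rangle}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\re}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[The Balitsky--Kovchegov equation with running coupling]{Geometric scaling for the Balitsky--Kovchegov equation: the running coupling case}
\author{Claude}
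\date{Autonomous unpublished manuscript}

\keywords{Airy function, Balitsky--Kovchegov equation, branching random walk, derivative martingale, kinetic equation, saturation scale}
\subjclass[2020]{60J80, 35C07, 45K05, 81V05}

\begin{abstract}
The Balitsky--Kovchegov equation with running coupling is a kinetic-type equation whose splitting rate is infinite and depends on the scale. We prove that, for a homogeneous target, its solutions converge uniformly to a rigid profile. We determine the position of the profile at rapidity $Y$ through the orders $Y^{1/2}$, $Y^{1/6}$, $1$ and $Y^{-1/6}$, with an error $Y^{-1/3+o(1)}$. All four coefficients are explicit, and none depends on the initial condition. This establishes the law of Mueller and Triantafyllopoulos for the saturation scale, as well as Mueller's prediction that this scale forgets the target. The parent dipole, smallest dipole and Balitsky kernels are all covered. The starting point is the representation of kinetic-type equations by continuous-time branching random walks, due to Bogus, Buraczewski and Marynych, and the profile comes from the derivative martingale.
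\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long-time behavior of the Balitsky--Kovchegov (BK) equation with running coupling. On the half-plane $\HH=\{\zeta\in\mathbb{C}:\re\zeta<1/2,\ \zeta\neq0\}$ put
$$
y_1=-\log|\zeta|^2,\qquad y_2=-\log|1-\zeta|^2,\qquad \Pi({\rm d}\zeta)=\frac{{\rm d}^2\zeta}{\pi|\zeta|^2|1-\zeta|^2},
$$
and write $\tau_if(x)=f(x+y_i)$. We study the Cauchy problem
\begin{equation}\label{eq:bk}
\partial_tu(t,x)=\cB u(t,x),\quad t>0,\qquad u(0,x)=u_0(x),\quad x\in\R,
\end{equation}
for a function $u$ with values in $[0,1]$, where
$$
\cB f(x)=\int_\HH a(x,\zeta)\big(\tau_1f+\tau_2f-f-\tau_1f\,\tau_2f\big)(x)\,\Pi({\rm d}\zeta).
$$
The rate $a(x,\zeta)$ is nonnegative and behaves like $1/x$ for large $x$.

The equation was derived, with constant $a$, by Balitsky \cite{Bal96} and Kovchegov \cite{Kov} to describe gluon saturation in quantum chromodynamics. The quantity $u(t,x)$ is the amplitude for a color dipole of size $r$ to scatter off a homogeneous target at rapidity $Y$. Here $x=-\log(r^2\Lambda^2)$ and $t=Y/b$, and $\Lambda$ and $b$ are the constants in the one-loop coupling $\bar\alpha_s=1/(bx)$. The decay of $a$ expresses asymptotic freedom and is called the running of the coupling. The \emph{saturation scale} $Q_s(Y)$ is the value of $1/r$ at which $u$ crosses a fixed level. A recent survey is \cite{Iancu}.

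Three predictions about \eqref{eq:bk} have been in use for more than twenty years. The first is
\begin{equation}\label{eq:mt}
\log\big(Q_s^2(Y)/\Lambda^2\big)=k_1Y^{1/2}-k_2Y^{1/6}+O(1)
\end{equation}
with explicit $k_1,k_2>0$. The leading term goes back to \cite{GLR,IIM}. The second was found by Mueller and Triantafyllopoulos \cite{MT} and rederived by Munier and Peschanski \cite{MP}, and Beuf \cite{Beuf} added three further terms. The second prediction is \emph{geometric scaling}: the amplitude becomes a function of $rQ_s(Y)$ alone, with an Airy function governing the deviations far ahead of the front \cite{MT,MP}. The third, due to Mueller \cite{Mue03}, is that $Q_s(Y)$ is asymptotically the same for all targets; see \cite{AAMSW} for numerical evidence. These works replace the nonlinearity by an absorbing wall or rely on formal expansions, and we know of no proof of any of the three statements. Our aim is to prove all of them.

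We begin with the spectral function. For $0<\re p<1$ one has the classical formula, see \cite{Mue94},
\begin{equation}\label{eq:chi}
\begin{split}
\chi(p)&:=\int_\HH\big(|\zeta|^{2p}+|1-\zeta|^{2p}-1\big)\,\Pi({\rm d}\zeta)\\
&=\sum_{k\geq0}\Big(\frac1{k+p}+\frac1{k+1-p}-\frac2{k+1}\Big).
\end{split}
\end{equation}
On $(0,1)$ the function $\chi$ is strictly convex and symmetric about $1/2$, with minimum $4\log2$. Hence $\chi(p)/p$ has a unique minimizer $\gamma\in(1/2,1)$. We put $v=\chi(\gamma)/\gamma=\chi'(\gamma)$. Numerically, $\gamma\approx0.6275$ and $v\approx4.88$.

Next come the hypotheses. Fix a smooth nonincreasing function $\alpha:\R\to(0,\infty)$ which is constant near $-\infty$ and equals $1/x$ for large $x$. Put $\lz=1+|y_1|$.
\begin{itemize}
\item[$(H_0)$] The function $u_0:\R\to[0,1]$ is locally Lipschitz, $u_0(x)+|u_0'(x)|\leq Ce^{-\gamma x}$, and $\liminf_{x\to-\infty}u_0(x)>0$.
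\item[$(H_1)$] The function $a$ is measurable, $0\leq a(x,\zeta)\leq C\alpha(x)$, and $|a(x,\zeta)-a(x',\zeta)|\leq C|x-x'|$. For every compact $K\subset\HH\setminus\R$ there is $c_K>0$ such that $a(x,\zeta)\geq c_K\alpha(x)$ for $x\in\R$, $\zeta\in K$.
\item[$(H_2)$] There is a function $h$ with $|h(\zeta)|\leq C\lz$ such that, for all large $x$ and all $\zeta\in\HH$,
$$
|xa(x,\zeta)-1-h(\zeta)/x|\leq C\lz^2/x^2 .
$$
\end{itemize}
Hypothesis $(H_0)$ holds for the usual initial conditions, such as $1-\exp(-qe^{-x})$ and $1-\exp(-qe^{-x}\log(e+e^{x/2}))$ with $q>0$. Hypotheses $(H_1)$ and $(H_2)$ hold for the parent dipole kernel $a=\alpha(x)$, for the smallest dipole kernel $a=\alpha(x+\max(y_1,0))$, and for the kernel of Balitsky \cite{Bal07}; see Remark \ref{rem:kernels}. We denote by $\chi_h(p)$ the integral in \eqref{eq:chi} with $h\,\Pi$ in place of $\Pi$.

For constant $a$ the function $1-u$ solves a kinetic-type equation with weights $|\zeta|^2$ and $|1-\zeta|^2$. Bogus, Buraczewski and Marynych \cite{BBM} represented such equations, for a finite splitting rate, by a continuous-time branching random walk. They showed that at the minimizer of the spectral function the self-similar limit is given by the derivative martingale. Steeper initial conditions were treated in \cite{BKM}; see also \cite{Aid,Graham}. In these scale invariant problems the correction to the front position is logarithmic, and the constant term depends on the initial condition. Power-like corrections involving the Airy function have been proved for time-dependent diffusivities and step distributions \cite{MZ,Mallein,NRR15}. Those results do not apply to \eqref{eq:bk}, where the rate depends on the position of each particle.

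Here is our result. In its statement $\chi$, its derivatives and $\chi_h$ are evaluated at $\gamma$, and $\xi=-2.338\ldots$ is the largest zero of the Airy function $\Ai$. The notion of solution is specified in Section \ref{sec:rep}.

\begin{thm}\label{thm:main}
Assume $(H_0)$, $(H_1)$ and $(H_2)$. Put
$$
\ell(t)=\Big(\frac{\chi''}{2\chi}\sqrt{2vt}\Big)^{1/3},\qquad m(t)=\sqrt{2vt}+\frac34\,\xi\,\ell(t)+m_0+\frac{\xi^2m_1}{\ell(t)},
$$
where
\begin{gather*}
m_0=\frac{\chi_h}{\chi}-\frac1\gamma-\frac{\chi'''}{6\chi''},\\
m_1=\frac{\chi^{(4)}}{40\chi''}-\frac1{24}\Big(\frac{\chi'''}{\chi''}\Big)^2+\frac{\chi'''}{12\gamma\chi''}+\frac1{72\gamma^2}-\frac{\chi''}{64\chi}.
\end{gather*}
Then the unique solution of \eqref{eq:bk} satisfies, for every $\kappa>0$,
\begin{equation}\label{eq:main1}
\sup_{z\in\R}\big|u(t,m(t)+z)-U(z)\big|=O(t^{-1/3+\kappa}),\quad t\to\infty.
\end{equation}
The profile $U(z)=1-\E\exp(-e^{-\gamma z}D)$ is given by Proposition \ref{prop:wave} and depends neither on $u_0$ nor on $a$. Moreover, for every $M>0$, uniformly in $0<z\leq M\ell(t)$,
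\begin{equation}\label{eq:main2}
u(t,m(t)+z)=U(z)\,\frac{\Ai(\xi+z/\ell(t))}{\Ai'(\xi)\,z/\ell(t)}\,\big(1+O(t^{-1/6})\big).
\end{equation}
\end{thm}

We shall see that $U'<0$. Thus, if the saturation scale is defined by a level $q\in(0,1)$, then
$$
\log\big(Q_s^2(Y)/\Lambda^2\big)=m(Y/b)+U^{-1}(q)+O(Y^{-1/3+\kappa}).
$$
This proves \eqref{eq:mt} with the predicted constants and shows that there is no term in $\log Y$. It also shows that the ratio of the saturation scales of any two targets tends to one. The last formal term of \cite{Beuf}, of order $Y^{-1/3}$, lies within our error and is not addressed here. Neither are kernels that change sign, nor targets that depend on the impact parameter.

The paper proceeds as follows. In Section \ref{sec:rep} we extend the representation of \cite{BBM} to rates that are infinite and depend on the position, and obtain a comparison principle. In Section \ref{sec:wave} we build $U$ from the derivative martingale. In Section \ref{sec:barriers} we attach an Airy tail to $U$ and turn the result into a subsolution and a supersolution. Theorem \ref{thm:main} is deduced in Section \ref{sec:proof}.

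\section{Representation of the solution by a branching process}\label{sec:rep}

The letters $c,C,M$ denote positive constants that may change from line to line. We write $e_p(x)=e^{-px}$, $f_+=\max(f,0)$ and $\|f\|=\sup_xe^{\gamma x}|f(x)|$. The quadratic part of $\cB$ is $-\cQ$, where
$$
\cQ f=\int a\,\tau_1f\,\tau_2f\dd\Pi,
$$
so that $\cB+\cQ$ is linear. The operators $\cB$ and $\cQ$ with $a\equiv1$ are denoted by $B$ and $Q$, and $L=B+Q$. Thus $Le_p=\chi(p)e_p$.

On $\HH$ we have $|1-\zeta|>\max(|\zeta|,1/2)$. Hence $y_2<\min(y_1,2)$, the image of $\Pi$ under $y_1$ has a bounded density, and $\int|y_2|\dd\Pi<\infty$. For $p\in(0,1)$ put $b_p(\zeta)=|\zeta|^{2p}+\min(|\zeta|,1)$. Then $\int b_p\lz^M\dd\Pi<\infty$ for every $M$, and
\begin{align}
|f|+|f'|\leq e_p\quad&\Longrightarrow\quad|\tau_1f|+|\tau_2f-f|\leq Cb_pe_p,\label{eq:lin}\\
|f|,|g|\leq e_{p/2}\quad&\Longrightarrow\quad\int|\tau_1f\,\tau_2g|\,\lz^M\dd\Pi\leq Ce_p.\label{eq:quad}
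\end{align}

A function $w(t,x)$ with values in $[0,1]$ is \emph{admissible} if it is locally Lipschitz and $\|w(t)\|+\|\partial_xw(t)\|$ is locally bounded in $t$. It is a \emph{solution} (\emph{subsolution}, \emph{supersolution}) if it is admissible and, for every $x$ and almost every $t$, the difference $\partial_tw-\cB w$ is zero (nonpositive, nonnegative).

Let $\Pi_n$ be the restriction of $\Pi$ to $\{|\zeta|>1/n\}$, which is a finite measure, and let $\cB_n$ be the corresponding operator. Consider the following particle system. A particle at $x$ splits at rate $a(x,\zeta)\Pi_n({\rm d}\zeta)$ into two particles placed at $x+y_1$ and $x+y_2$, independently of the others. The population is dominated by a Yule process, so it is finite at all times. We denote the positions at time $t$ by $X^n_k(t)$, and write $\E_x$ when the ancestor is at $x$. For constant $a$ this is a branching random walk of the kind used in \cite{BBM}. In physical terms it is a truncation of Mueller's dipole cascade \cite{Mue94}.

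\begin{prop}\label{prop:rep}
Assume $(H_0)$ and $(H_1)$. Problem \eqref{eq:bk} has exactly one solution, namely
\begin{equation}\label{eq:rep}
u(t,x)=\lim_{n\to\infty}u_n(t,x),\qquad u_n(t,x)=1-\E_x\prod_k\big(1-u_0(X^n_k(t))\big).
\end{equation}
If a subsolution lies below a supersolution at time $0$, it stays below it on their common time interval.
\end{prop}

The proof rests on a stability estimate which is uniform in $n$. Put
$$
C_0=\sup a\cdot\int\big||\zeta|^{2\gamma}+|1-\zeta|^{2\gamma}-1\big|\dd\Pi<\infty.
$$

\begin{lem}\label{lem:stab}
Let $f,g:[0,T]\times\R\to[0,1]$ be measurable and absolutely continuous in $t$, with $\sup_t\|f(t)\|<\infty$. Suppose that
$$
\partial_t(f-g)\leq\cB_nf-\cB_ng+\omega(t)e_\gamma
$$
for every $x$ and almost every $t$, where $\omega\geq0$. Then $k(t)=\|(f-g)_+(t)\|$ satisfies $k(t)\leq e^{C_0t}\big(k(0)+\int_0^t\omega\big)$.
\end{lem}

\begin{proof}
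Let $\lambda=\sup a\cdot\Pi_n(\HH)$. On $[0,1]^2$ the function $(p,q)\mapsto p+q-pq$ is nondecreasing and $1$-Lipschitz in each variable. Therefore
\begin{multline*}
\cB_nf-\cB_ng+\lambda(f-g)\\
\leq\int a\,(\tau_1+\tau_2)(f-g)_+\dd\Pi_n+\Big(\lambda-\int a\dd\Pi_n\Big)(f-g)_+\leq(\lambda+C_0)k(t)e_\gamma .
\end{multline*}
It follows that
$$
e^{\lambda t}k(t)\leq k(0)+\int_0^te^{\lambda t'}\big((\lambda+C_0)k(t')+\omega(t')\big)\dd t',
$$
and Gronwall's inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rep}]
If $f$ takes values in $[0,1]$, then \eqref{eq:lin} and $2\gamma>1$ give
\begin{equation}\label{eq:trunc}
\|\cB f-\cB_nf\|\leq C(\|f\|+\|f'\|)/n .
\end{equation}
So Lemma \ref{lem:stab} applies to a subsolution and a supersolution with $\omega=C/n$. Letting $n\to\infty$ we get the comparison principle, and hence uniqueness.

We turn to existence. Put $\phi=1-u_n$ and $\lambda(x)=\int a(x,\cdot)\dd\Pi_n$. Conditioning on the first split gives
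$$
\phi(t,x)=e^{-\lambda(x)t}\phi(0,x)+\int_0^te^{-\lambda(x)(t-t')}\int a\,\tau_1\phi(t',x)\,\tau_2\phi(t',x)\dd\Pi_n\dd t',
$$
that is, $\partial_tu_n=\cB_nu_n$. The process $e^{-C_0t}\sum_ke^{-\gamma X^n_k(t)}$ is a nonnegative supermartingale, whence $\|u_n(t)\|\leq e^{C_0t}\|u_0\|$.

For $y\in(0,1]$ the function $u_n(t,\cdot+y)$ solves the truncated equation with rate $a(\cdot+y,\zeta)$. We apply Lemma \ref{lem:stab} to this function and $u_n$, in both orders. By $(H_1)$ we may take $\omega=C_ny\|u_n(t)\|$, which shows that $\|\partial_xu_n(t)\|$ is locally bounded for each $n$. By \eqref{eq:lin} we may then take $\omega=Cy(\|u_n(t)\|+\|\partial_xu_n(t)\|)$ with $C$ independent of $n$. Gronwall's inequality now bounds $\|\partial_xu_n(t)\|$ uniformly in $n$ and $t\leq T$.

Finally, \eqref{eq:trunc} and Lemma \ref{lem:stab} yield $\|u_n(t)-u_{n'}(t)\|\leq C/n$ for $n'>n$ and $t\leq T$. The limit is admissible. By \eqref{eq:lin} and dominated convergence it satisfies the integrated form of \eqref{eq:bk}.
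\end{proof}

\begin{rem}\label{rem:kernels}
For the parent dipole and smallest dipole kernels, $(H_1)$ and $(H_2)$ are immediate, with $h=0$ and $h=-(y_1)_+$ respectively. With $\alpha_i=\alpha(x+y_i)$ and $\beta=\alpha_2/\alpha_1-1\geq0$, Balitsky's kernel is
$$
a=\alpha(x)\Big[1+|1-\zeta|^2\Big(\frac{\alpha_1}{\alpha_2}-1\Big)+|\zeta|^2\Big(\frac{\alpha_2}{\alpha_1}-1\Big)\Big]=\alpha(x)\frac{|1+\beta\zeta|^2}{1+\beta}.
$$
The function $1/\alpha$ has bounded first and second derivatives. Hence $\beta+|\partial_x\beta|\leq C(y_1-y_2)\leq2C/|\zeta|$ and $|\partial_x\beta|\leq C(1+\beta)$. Together with $|1+\beta\zeta|\geq|\operatorname{Im}\zeta|/|\zeta|$, this gives $(H_1)$. If $x$ is large and $|y_1|,|y_2|\leq x/2$, then $\beta=(y_1-y_2)/(x+y_2)$, and expansion in $\beta$ gives $(H_2)$ with $h=(y_1-y_2)(2\re\zeta-1)$. Otherwise $\lz\geq cx$, and $(H_2)$ holds because $xa$ is bounded.
\end{rem}

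\section{The derivative martingale and the limiting profile}\label{sec:wave}

Near the front the coupling is almost constant. The profile should therefore be a traveling wave of the equation with $a\equiv1$.

\begin{prop}\label{prop:wave}
There is a random variable $D$ with values in $(0,\infty)$ such that $U(z)=1-\E\exp(-e^{-\gamma z}D)$ has the following properties.
\begin{itemize}
\item[(i)] $vU'+BU=0$, $\ 0<-U'\leq\gamma U$, and $1-U(z)+|U'(z)|\leq Ce^{cz}$.
\item[(ii)] There is $A>0$ such that $R(z):=U(z)-Aze^{-\gamma z}$ satisfies $|R|+|R'|\leq C_pe_p$ on $\R$ for every $p\in(\gamma,1)$.
\end{itemize}
\end{prop}

Part (ii) fixes the translate of $U$, since it excludes a term ${\rm const}\cdot e^{-\gamma z}$. The value of $m_0$ refers to this normalization. The proof of Theorem \ref{thm:main} works for any $U$ as in the proposition, so the theorem also shows that $U$ is unique.

We use the following part of \cite[Proposition 3.2]{BBM}. Let $A_1,A_2$ be positive random variables, let $\Phi(p)=\E(A_1^p+A_2^p)-1$, and let $p_\infty=\sup\{p:\Phi(p)<\infty\}$. Suppose that $\Phi(p)/p$ attains its minimum at $\gamma^*\in(0,p_\infty)$. Then the derivative martingale of the associated continuous-time branching random walk yields in the limit an a.s.\ positive and finite random variable $D_\infty$, and
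\begin{equation}\label{eq:fp}
D_\infty\overset{d}{=}\mathcal{U}^{\Phi(\gamma^*)}\big(A_1^{\gamma^*}D_\infty^{(1)}+A_2^{\gamma^*}D_\infty^{(2)}\big).
\end{equation}
Here $\mathcal{U}$ is uniform on $(0,1)$, the $D_\infty^{(i)}$ are copies of $D_\infty$, and $\mathcal U$, $(A_1,A_2)$, $D_\infty^{(1)}$, $D_\infty^{(2)}$ are independent. For part (ii) we follow the Laplace transform method for nonlocal waves, as in \cite{CC}.

\begin{proof}[Proof of Proposition \ref{prop:wave}]
{\sc Part (i).} Define $\chi_n$ by the integral in \eqref{eq:chi} with $\Pi_n$ in place of $\Pi$. The functions $p\chi_n'(p)-\chi_n(p)$ are strictly increasing on $(0,1)$ and converge to $p\chi'(p)-\chi(p)$. So for large $n$ the function $\chi_n(p)/p$ has a minimizer $\gamma_n\in(1/2,1)$ with minimum $v_n$, and $\gamma_n\to\gamma$, $v_n\to v$.

Let $\lambda_n=\Pi_n(\HH)$. We apply \eqref{eq:fp} to $(A_1,A_2)=(|\zeta|^2,|1-\zeta|^2)$, where $\zeta$ has law $\Pi_n/\lambda_n$, so that $\Phi=\chi_n/\lambda_n$. Let $D_n$ be the multiple of $D_\infty$ for which $U_n(z)=1-\E\exp(-e^{-\gamma_nz}D_n)$ satisfies $U_n(0)=1/2$. Equation \eqref{eq:fp} reads
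$$
1-U_n(z)=\int_0^\infty e^{-\lambda_nt}\int\big[(1-\tau_1U_n)(1-\tau_2U_n)\big](z+v_nt)\dd\Pi_n\dd t .
$$
Differentiating in $z$ we obtain
\begin{equation}\label{eq:waven}
\int\tau_1U_n\,(1-\tau_2U_n)\dd\Pi_n=-v_nU_n'+\int(U_n-\tau_2U_n)\dd\Pi_n .
\end{equation}
Differentiation under the expectation gives, uniformly in $n$,
\begin{equation}\label{eq:der}
0<-U_n'\leq\gamma_nU_n,\qquad|U_n^{(k)}|\leq C_kU_n,\qquad|U_n'(z)|\leq C(1-U_n(z+2)).
\end{equation}
Since $U_n$ decreases and $y_2<2$, the right-hand side of \eqref{eq:waven} at the point $z$ is at most
$$
C\sup_{[z,z+2]}|U_n'|\leq C\min\big(U_n(z),\,1-U_n(z+4)\big).
$$

Let $\varpi(l)=\Pi\{e^{-l/2}\leq|\zeta|<1/2\}$, which tends to infinity with $l$. On this set $y_1\leq l$ and $y_2>-1$. So for $n>e^{l/2}$ the left-hand side of \eqref{eq:waven} is at least $\frac12\varpi(l)U_n(z+l)$ if $z\geq1$, and at least $\frac12\varpi(l)(1-U_n(z-1))$ if $z\leq-l$. Fixing $l$ large we get
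\begin{gather*}
U_n(z+l)\leq\tfrac12U_n(z),\quad z\geq1,\\
1-U_n(z-1)\leq\tfrac12\big(1-U_n(z+4)\big),\quad z\leq-l.
\end{gather*}
Hence $U_n(z)\leq Ce^{-cz}$ and $1-U_n(z)\leq Ce^{cz}$, uniformly in large $n$. In particular $(\log D_n)$ is tight. Along a subsequence $D_n$ converges in law to some $D\in(0,\infty)$, and $U_n\to U$ locally uniformly with all derivatives. The bounds \eqref{eq:der} and the exponential bounds pass to the limit, and so does \eqref{eq:waven} by dominated convergence. This proves (i).

\smallskip
\noindent{\sc Part (ii).} Write $\hat f(p)=\int_\R e^{pz}f(z)\dd z$. Let $\gamma_0$ be the supremum of those $p>0$ for which $\hat U(p)<\infty$. It is positive by the exponential decay of $U$, and $\gamma_0\leq\gamma$ because $-U'\leq\gamma U$. By monotonicity, $U\leq C_pe_p$ for $0<p<\gamma_0$.

Put $q=QU$. By \eqref{eq:quad} and \eqref{eq:der}, the function $q$ and all its derivatives are $O(e_p)$ for $0<p<\min(2\gamma_0,1)$. So $\hat q$ is analytic in the strip $0<\re p<\min(2\gamma_0,1)$, and it decays faster than any power in closed substrips. By (i) and Fubini's theorem,
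$$
(\chi(p)-vp)\,\hat U(p)=\hat q(p),\qquad0<\re p<\gamma_0 .
$$
The line $vp$ is tangent to $\chi$ at $\gamma$. Subtracting from each term of \eqref{eq:chi} its own tangent, we find
$$
\frac{\chi(p)-vp}{(p-\gamma)^2}=\sum_{k\geq0}\Big(\frac1{(k+\gamma)^2(k+p)}+\frac1{(k+1-\gamma)^2(k+1-p)}\Big).
$$
For $0<\re p<1$ every summand has positive real part. Thus the sum does not vanish, and its modulus is at least $c/(1+|p|^2)$ in closed substrips.

The abscissa of convergence of the Laplace transform of a nonnegative function is a singular point \cite[Chapter II, \S5]{Widder}. Hence $\gamma_0=\gamma$. Since $2\gamma>1$, the function $\hat U$ extends meromorphically to $0<\re p<1$. Its only pole is $\gamma$, and the pole is double because $\hat q(\gamma)>0$. Moving the line of integration in the inversion formula to $\re p=p'\in(\gamma,1)$ gives
$$
U(z)=(A'z+A'')e^{-\gamma z}+O(e^{-p'z}),\qquad z\in\R,
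$$
with $A'>0$. The remainder obeys the same bound after differentiation. A translation of $U$, which amounts to multiplying $D$ by a constant, removes $A''$.
\end{proof}

\section{Barriers with an Airy tail}\label{sec:barriers}

From now on $(H_0)$, $(H_1)$ and $(H_2)$ are in force.

\begin{prop}\label{prop:barriers}
For every $\kappa\in(0,1/4)$ there are a supersolution $w^+$ and a subsolution $w^-$, defined for $t\geq0$, with the following properties.
\begin{itemize}
\item[(i)] $w^+(0)\geq u_0$.
\item[(ii)] The function $w^-(0)$ vanishes on a right half-line, and $\cB w^-(0)\geq c_0w^-(0)$ for some $c_0>0$.
\item[(iii)] For every fixed $T\geq0$, relations \eqref{eq:main1} and \eqref{eq:main2} hold with $w^\pm(t-T,\cdot)$ in place of $u(t,\cdot)$.
\end{itemize}
\end{prop}

Ahead of the front we solve the linearized equation by an Airy expansion, as in the formal works \cite{Beuf,MT,MP}. We then glue this solution to $U$, as is done for the Fisher--KPP equation in \cite{EvS,NRR19}. Near the front the gluing produces an error much larger than the accuracy we need for the speed. We absorb it by multiplying the barrier by a factor close to $1$. Because the nonlinearity is concave, this gains a multiple of $\cQ$, which is located exactly where the error is.

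If the front is at $\rho$, we use the variables
$$
\eps=\rho^{-1/3},\qquad z=x-\rho,\qquad s=\eps z,\qquad\text{so that}\qquad x/\rho=1+\eps^2s.
$$
When $\rho$ depends on $t$, the time derivative of a function of $(\eps,z)$ at fixed $x$ is
$$
\partial_t=\dot\rho\,\cT,\qquad\cT=-\partial_z-\tfrac13\eps^4\partial_\eps .
$$

\subsection{The linear problem}
Put $d_k=\chi^{(k)}(\gamma)/(k!\,\chi(\gamma))$, $d=d_2$, $v_2=\xi d^{1/3}$, and
$$
\Psi_0(s)=\frac{d^{1/3}\Ai(\xi+d^{-1/3}s)}{\Ai'(\xi)},\qquad H=d\,\partial_s^2-(s+v_2).
$$
Then $H\Psi_0=0$, $\Psi_0(s)=s+O(s^3)$ near $0$, and $\Psi_0>0$ on $(0,\infty)$. Let $\cV$ be the linear span of the derivatives $G_j=\Psi_0^{(j)}$, $j\geq0$. Differentiating $H\Psi_0=0$ gives
\begin{equation}\label{eq:rec}
HG_j=jG_{j-1},\qquad\text{that is,}\qquad(s+v_2)G_j=dG_{j+2}-jG_{j-1}.
\end{equation}
So $\cV$ is invariant under $\partial_s$ and under multiplication by $s$, and $H$ maps $\cV$ onto $\cV$. By the classical asymptotics of $\Ai$, the elements of $\cV$ grow at most polynomially as $s\to-\infty$ and are $O(\exp(-cs^{3/2}))$ as $s\to+\infty$.

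For $V(\eps)=v(1+v_2\eps^2+v_3\eps^3+v_4\eps^4+v_5\eps^5)$ consider the operator
\begin{multline*}
\mathcal{P}=(1+\eps^2s)V(\eps)\big[\gamma-\eps\partial_s-\tfrac13\eps^3(s\partial_s+\eps\partial_\eps-1)\big]\\
-\chi(\gamma-\eps\partial_s)-\eps^3(1-\eps^2s)\,\chi_h(\gamma-\eps\partial_s),
\end{multline*}
in which $\chi$ and $\chi_h$ stand for their Taylor polynomials of degree $5$ at $\gamma$, and $\partial_\eps$ is taken at fixed $s$. It acts on the space $\cV[\eps]$ of polynomials in $\eps$ with coefficients in $\cV$.

\begin{lem}\label{lem:formal}
There are numbers $v_3,v_4,v_5$ and functions $\Psi_1,\Psi_2,\Psi_3\in\cV$ with $\Psi_j(0)=\Psi_j'(0)=0$ such that $\Psi=\sum_{j=0}^3\eps^j\Psi_j$ satisfies $\mathcal{P}\Psi\in\eps^6\cV[\eps]$. Moreover,
\begin{gather*}
v_3=m_0,\\
v_4=\frac23v_2^2+\frac{v_2^2}{d}\Big(\frac{d_4}{5d}-\frac{d_3^2}{4d^2}+\frac{d_3}{6\gamma d}+\frac1{108\gamma^2}\Big).
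\end{gather*}
\end{lem}

\begin{proof}
Write $g=1/\gamma$, $h_0=\chi_h(\gamma)/\chi(\gamma)$ and $h_1=\chi_h'(\gamma)/\chi(\gamma)$. Since $\chi(\gamma)=v\gamma$ and $\chi'(\gamma)=v$,
$$
\mathcal{P}/\chi(\gamma)=-\eps^2H+\eps^3\big(K_1-\tfrac g3\eps\partial_\eps\big)+\eps^4K_2+\ldots,
$$
where
\begin{align*}
K_1&=v_3-h_0-g(s+v_2)\partial_s-\tfrac g3(s\partial_s-1)+d_3\partial_s^3,\\
K_2&=v_4+v_2s+(h_1-gv_3)\partial_s-d_4\partial_s^4 .
\end{align*}
For $j\geq1$ the coefficient of $\eps^{j+2}$ in $\mathcal{P}\Psi$ vanishes if $H\Psi_j=v_{j+2}\Psi_0+f_j$, where $f_j\in\cV$ is determined by the previous steps.

Put $J(f)=d^{-1}\int_0^\infty f\Psi_0\dd s$. Integration by parts gives $J(Hf)=f(0)$ for $f\in\cV$. By \eqref{eq:rec}, $J(G_j)=G_{j+1}(0)/(j+1)$, and in particular $J(\Psi_0)=1$. Choose $v_{j+2}=-J(f_j)$ and any solution $\Psi_j\in\cV$. Then $\Psi_j(0)=0$, and adding a multiple of $\Psi_0$ makes $\Psi_j'(0)=0$.

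It remains to compute $v_3$ and $v_4$. From \eqref{eq:rec} at $s=0$, the values of $J(G_j)$ for $j=0,1,2,3,4,5,7$ are
$$
1,\quad0,\quad\frac{v_2}{3d},\quad\frac1{2d},\quad\frac{v_2^2}{5d^2},\quad\frac{v_2}{d^2},\quad\frac{3v_2^2}{2d^3}.
$$
Let $k=v_3-h_0+\frac53g$ and $\nu=d_3/d-\frac43g$. Then \eqref{eq:rec} gives
$$
K_1G_j=\big(k+\tfrac43gj\big)G_j+\tfrac13gv_2G_{j+1}+\nu d\,G_{j+3}.
$$
The condition $J(K_1G_0)=0$ means $k=-\nu/2$, that is, $v_3=h_0-g-d_3/(2d)=m_0$. Hence
$$
\Psi_1=-\frac{v_2^2}{d}\Big(\frac g6+\frac\nu4\Big)G_0-\frac\nu2G_1+\frac{gv_2}6G_2+\frac{\nu d}4G_4 .
$$
The next condition is $J(K_2G_0)+J((K_1-\frac g3)\Psi_1)=0$. Its first term equals $v_4-\frac23v_2^2-d_4v_2^2/(5d^2)$. For $j=0,1,2,4$ the values of $J((K_1-\frac g3)G_j)$ are
$$
-\frac g3,\qquad\frac{v_2^2}{d}\Big(\frac g9+\frac\nu5\Big),\qquad\frac{v_2}{d}\Big(\frac{17g}{18}+\frac{5\nu}6\Big),\qquad\frac{v_2^2}{d^2}\Big(\frac{4g}3+\frac{7\nu}5\Big).
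$$
So the second term equals
$$
\frac{v_2^2}{d}\Big(\frac{\nu^2}4+\frac{g\nu}2+\frac{23g^2}{108}\Big)=\frac{v_2^2}{d}\Big(\frac{d_3^2}{4d^2}-\frac{gd_3}{6d}-\frac{g^2}{108}\Big),
$$
which gives the stated value of $v_4$.
\end{proof}

\subsection{The approximate solutions}
Fix $\kappa\in(0,1/4)$ and put
$$
\eta=\eps^{2-\kappa},\qquad\theta=\eps^{3-2\kappa},\qquad\delta=\eps^2\theta=\eps^{5-2\kappa}.
$$
For each choice of sign let $\rho=\rho^\pm(t)$ solve
\begin{equation}\label{eq:ode}
\rho\,\dot\rho=V(\eps)\pm\delta,\qquad\rho(0)=\rho_0 .
\end{equation}
The number $\rho_0$ will be large. Then $\rho$ increases to infinity and $\eps$ is small for all $t\geq0$. The constants in this subsection do not depend on $\eps$ or $\rho_0$.

Let $\varphi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. From now on $e_p$ means $e^{-pz}$. Define
$$
E=A\,e_\gamma\,\eps^{-1}\Psi(\eps,\eps z),\qquad P^\pm=E-Aze_\gamma\pm\theta e_\gamma,\qquad F^\pm=U+\varphi P^\pm .
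$$
Near $s=0$ we have $\Psi_0(s)=s+O(s^3)$ and $\Psi_j(s)=O(s^2)$ for $j\geq1$. Therefore
\begin{equation}\label{eq:P}
|P^\pm|+|\partial_zP^\pm|+|\eps\partial_\eps P^\pm|\leq C\eps^2(1+|z|)^Me_\gamma,\qquad z\in\R.
\end{equation}
We shall also use the decomposition
\begin{equation}\label{eq:dec}
F^\pm=E\pm\theta e_\gamma+R-(1-\varphi)P^\pm .
\end{equation}
Put $Z=A\eps^{-1}\Psi_0(s)$. For every $S>0$ there is $c_S>0$ such that
\begin{equation}\label{eq:Z}
Z\geq c_Sz\quad\text{for }0\leq s\leq S;\qquad\text{also}\quad e^{\gamma z}F^\pm=Z+O(1)\quad\text{for }z\geq1.
\end{equation}

\begin{lem}\label{lem:shape}
For small $\eps$ we have $F^\pm\leq1$ and $F^+>0$ everywhere, $F^+\geq\frac12\theta e_\gamma$ for $z\geq0$, and $F^-<0$ for $s\geq\log(1/\eps)$. Moreover, $\cT F^-\geq0$ wherever $F^->0$.
\end{lem}

\begin{proof}
For $z\leq0$ we have $F^\pm=U$ and $\cT F^\pm=-U'>0$. For $z\geq0$ we have $F^\pm=U+O(\eps^2)$ and $\cT F^\pm=-U'+O(\eps^2)$ by \eqref{eq:P}. As $U(0)<1$, this gives $F^\pm\leq1$. It also settles all the claims on any fixed half-line $z\leq z_0$.

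For $z\geq1$ write $e^{\gamma z}F^\pm=W\pm\theta$, where $W=A\eps^{-1}\Psi+e^{\gamma z}R$. Since $\cT\theta<0$,
$$
e^{\gamma z}\cT F^-\geq\gamma(W-\theta)+\cT W .
$$
Note that $\cT(\eps^{-1}\Psi)\in-\Psi_0'+\eps\cV[\eps]$, and that $e^{\gamma z}R$ and its derivative are $O(e^{-cz})$. Fix $s_0>0$ with $\Psi_0'<0$ on $[s_0,\infty)$. There are three ranges.

If $z_0\leq z\leq s_0/\eps$, then $W\geq cz-C$ by \eqref{eq:Z}, and $\cT W=O(1)$. The claims hold there once $z_0$ is large.

If $s_0\leq s\leq\log(1/\eps)$, then every $f\in\cV$ satisfies $|f|\leq Cs^M\min(\Psi_0,|\Psi_0'|)$. This minimum is at least $\exp(-C\log^{3/2}(1/\eps))$, whereas $e^{-cz}\leq e^{-cs_0/\eps}$. Hence $W=(1+o(1))Z>0$ and $\cT W=-(1+o(1))A\Psi_0'>0$, which gives the claims.

If $s\geq\log(1/\eps)$, then $W=o(\theta)$, so that $e^{\gamma z}F^\pm=\pm\theta(1+o(1))$.
\end{proof}

The next lemma is the main estimate.

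\begin{lem}\label{lem:key}
If $\rho_0$ is large, then for all $t\geq0$ and $x\in\R$,
$$
\Delta^\pm:=\pm(\partial_tF^\pm-\cB F^\pm)+\eta\,\cQ F^\pm\geq c\,\delta\rho^{-1}|F^\pm| .
$$
\end{lem}

\begin{proof}
We omit the sign from $F^\pm$, $P^\pm$ and $\Delta^\pm$.

\smallskip
\noindent{\sc Step 1: ahead of the front.} Let $z\geq2$, so that $x>\rho$. We introduce the linear operator
$$
\cD f=x(\partial_tf-\cB f-\cQ f)=(1+\eps^2s)(V\pm\delta)\cT f-\int xa\,(\tau_1f+\tau_2f-f)\dd\Pi
$$
and apply it to each term of \eqref{eq:dec}. By $(H_2)$,
\begin{equation}\label{eq:xa}
xa=1+h/x+O(\eps^6\lz^2)=1+O(\eps^3\lz^2).
\end{equation}

We start with $E$. For $f\in\cV$ Taylor's formula gives, uniformly in $s\geq0$,
$$
e^{-\gamma y_1}f(s+\eps y_1)+e^{-\gamma y_2}f(s+\eps y_2)-f(s)=\sum_{k=0}^5\frac{\eps^kf^{(k)}(s)}{k!}\,\mu_k+O(\eps^6b_\gamma\lz^M),
$$
where $\mu_k=y_1^ke^{-\gamma y_1}+y_2^ke^{-\gamma y_2}-{\bf1}_{\{k=0\}}$. We have $|\mu_k|\leq Cb_\gamma\lz^k$ and
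$$
\int\mu_k\dd\Pi=(-1)^k\chi^{(k)}(\gamma),\qquad\int h\mu_k\dd\Pi=(-1)^k\chi_h^{(k)}(\gamma).
$$
We integrate against $xa\,\Pi$, using \eqref{eq:xa} and $1/x=\eps^3(1-\eps^2s)+O(\eps^7s^2)$. Powers of $s$ are harmless, because they multiply elements of $\cV$. Since
$$
\cT E=Ae_\gamma\eps^{-1}\big[\gamma-\eps\partial_s-\tfrac13\eps^3(s\partial_s+\eps\partial_\eps-1)\big]\Psi,
$$
the outcome is
$$
\cD E=Ae_\gamma\eps^{-1}\big(\mathcal{P}\Psi+O(\eps^6)\big)\pm\delta(1+\eps^2s)\cT E .
$$
By Lemma \ref{lem:formal} and $\eps^5\leq\delta$, this gives
\begin{equation}\label{eq:DE}
\pm\cD E\geq\delta e_\gamma\big[\gamma(1+\eps^2s)Z-C\big].
\end{equation}

Next, $V\pm\delta=v+O(\eps^2)$ and $v\gamma=\chi(\gamma)>2$. Hence
\begin{equation}\label{eq:Dtheta}
\cD(\theta e_\gamma)=\theta e_\gamma\big[(1+\eps^2s)(\chi(\gamma)+O(\eps^2))-\chi(\gamma)+O(\eps^3)\big]\geq\delta e_\gamma(s-C).
\end{equation}

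The remaining terms decay faster. Put $p=1-\kappa(1-\gamma)/3\in(\gamma,1)$. The function $ze_\gamma$ is annihilated by $v\partial_z+L$, because $\chi(\gamma)=v\gamma$ and $\chi'(\gamma)=v$. So Proposition \ref{prop:wave} gives $vR'+LR=QU$ and $|R|+(1+z_+)|R'|\leq Ce_p$. With \eqref{eq:lin} and \eqref{eq:xa} we obtain
$$
\cD R=-QU+O(\eps^2e_p).
$$
The function $(1-\varphi)P$ vanishes for $z\geq1$. By \eqref{eq:P}, it and its derivative are $O(\eps^2e_p)$ on $\R$. Thus $\cD((1-\varphi)P)=O(\eps^2e_p)$. Finally, $U\leq Ce_{p/2}$ and $|\varphi P|\leq C\eps^2e_{p/2}$, so \eqref{eq:quad} and \eqref{eq:xa} give
$$
x\cQ F=QU+O(\eps^2e_p).
$$
Also $QU(z)\geq U(0)^2\,\Pi\{|\zeta|\geq e^{z/2}\}\geq ce^{-z}$.

We insert these estimates into $x\Delta=\pm(\cD F+x\cQ F)+\eta x\cQ F$. The two terms $QU$ in the parentheses cancel, and
$$
x\Delta\geq\delta e_\gamma\big[\gamma(1+\eps^2s)Z+s-C\big]+c\eta e^{-z}-C\eps^2e_p .
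$$
By the inequality between the arithmetic and geometric means,
$$
\eta e^{-z}+\delta e_\gamma\geq(\eta e^{-z})^{1-\kappa/3}(\delta e_\gamma)^{\kappa/3}=\eps^{2-\kappa^2/3}e_p .
$$
So for small $\eps$ we have $c\eta e^{-z}-C\eps^2e_p\geq-\delta e_\gamma$. By \eqref{eq:Z}, the sum $Z+s$ exceeds any prescribed constant for all $z\geq z_1$, provided that $z_1$ is large; the choice of $z_1$ does not depend on $\eps$. We can therefore fix $z_1\geq2$ such that, for $z\geq z_1$,
$$
x\Delta\geq c\,\delta e_\gamma(1+\eps^2s)(Z+1)\geq c\,\delta\,\frac x\rho\,|F| .
$$

\smallskip
\noindent{\sc Step 2: at and behind the front.} Let $z\leq z_1$, so that $\alpha(x)\geq c/\rho$. Denote by $I=\tau_1U(1-\tau_2U)+\tau_2U-U$ the integrand of $BU$. As $y_2<2$, Proposition \ref{prop:wave}(i) gives $|I|\leq Ce^{cz}(\tau_1U+|y_2|)$. Moreover, $\int\tau_1U\,\lz^2\dd\Pi\leq C(1+|z|)^3$. Hence, with a smaller $c$,
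$$
\int|I|\,\lz^2\dd\Pi\leq Ce^{cz}.
$$
If $x\geq\rho/2$, then $|a-1/\rho|\leq C(\lz^2+|z|)/\rho^2$ by $(H_2)$. Thus $\cB U=-vU'/\rho+O(\rho^{-2})$, while $\partial_tU=-(v+O(\eps^2))U'/\rho$. If $x<\rho/2$, then both $\cB U$ and $\partial_tU$ are $O(e^{-c\rho})$. In either case
$$
|\partial_tU-\cB U|\leq C\eps^2\alpha(x).
$$

The function $f=\varphi P$ is supported in $[0,\infty)$, and $|f|+|\partial_zf|+|\cT f|\leq C\eps^2e^{-z/2}$. Recall that $y_1$ has a bounded density under $\Pi$, and note that $\tau_2f=0$ unless $z\geq-2$. It follows that
$$
\int\big(|\tau_1f|+|\tau_2f-f|+\tau_1U\,|\tau_2f|\big)\dd\Pi\leq C\eps^2 .
$$
Consequently $\cB F-\cB U$, $\cQ F-\cQ U$ and $\partial_tF-\partial_tU$ are all $O(\eps^2\alpha(x))$. On the other hand, integrating over one closed disc in $\HH\setminus\R$ and using $(H_1)$, we get $\cQ U\geq c\alpha(x)$. Altogether, for small $\eps$,
$$
\Delta\geq(c\eta-C\eps^2)\alpha(x)\geq c\eta/\rho .
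$$
This suffices, since $\eta\geq\delta$ and $|F|\leq1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:barriers}]
Put
$$
\lambda^\pm=(1-\eta)^{\mp1},\qquad f^\pm=\lambda^\pm F^\pm,\qquad w^+=\min(f^+,1),\qquad w^-=\max(f^-,0).
$$
By Lemma \ref{lem:shape} the functions $w^\pm$ take values in $[0,1]$, and by \eqref{eq:dec} and Proposition \ref{prop:wave} they are admissible. For large $\rho_0$ we have
$$
|\dot\lambda^\pm|\leq C\eta\eps^3/\rho=C\eps^\kappa\delta/\rho .
$$
So Lemma \ref{lem:key} implies
\begin{equation}\label{eq:f}
\partial_tf^+\geq\lambda^+(\cB F^+-\eta\cQ F^+),\qquad\partial_tf^-\leq\lambda^-(\cB F^-+\eta\cQ F^-).
\end{equation}

We check that $w^+$ is a supersolution. Fix $x$. At almost every time with $w^+=1$ we have $\partial_tw^+=0\geq\cB w^+$. For real $p,q$,
$$
1-(1-p)_+(1-q)_+\leq p+q-pq+(p-1)_+(q-1)_+ .
$$
Also $(f^+-1)_+\leq(\lambda^+-1)F^+$, because $0\leq F^+\leq1$. Hence, where $w^+<1$,
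$$
\cB w^+\leq\cB f^++(\lambda^+-1)^2\cQ F^+=\lambda^+(\cB F^+-\eta\cQ F^+)\leq\partial_tw^+ .
$$

The argument for $w^-$ is similar. At almost every time with $w^-=0$ we have $\partial_tw^-=0\leq\cB w^-$. The function $p+q-pq$ is nondecreasing in each variable on $(-\infty,1]^2$. Hence, where $w^->0$,
\begin{equation}\label{eq:sub}
\cB w^-\geq\cB f^-=\lambda^-(\cB F^-+\eta\cQ F^-)\geq\partial_tw^-,
\end{equation}
the last step by \eqref{eq:f}.

\smallskip
\noindent{\sc Part (i).} Let $t=0$ and let $\rho_0$ be large. For $x\leq\rho_0/2$ we have $F^+\geq1-Ce^{-c\rho_0}\geq1-\eta$, so $w^+=1$. For $\rho_0/2\leq x\leq\rho_0$ we have $w^+\geq U(0)\geq\|u_0\|e^{-\gamma x}$. For $x\geq\rho_0$, Lemma \ref{lem:shape} gives $w^+\geq\frac12\theta e^{\gamma\rho_0}e^{-\gamma x}\geq\|u_0\|e^{-\gamma x}$. We now fix $\rho_0$.

\smallskip
\noindent{\sc Part (ii).} The first claim is contained in Lemma \ref{lem:shape}. Where $w^->0$, that lemma gives $\partial_tF^-\geq0$. So by \eqref{eq:sub} and Lemma \ref{lem:key},
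$$
\cB w^-\geq\lambda^-(\Delta^-+\partial_tF^-)\geq c\,\delta\rho^{-1}w^- .
$$
Where $w^-=0$ we have $\cB w^-\geq0$. Taking $t=0$ proves (ii).

\smallskip
\noindent{\sc Part (iii).} Separating the variables in \eqref{eq:ode} we obtain
$$
2vt=\rho^2-\tfrac32v_2\rho^{4/3}-2v_3\rho+3(v_2^2-v_4)\rho^{2/3}+O(\rho^{(1+2\kappa)/3}).
$$
With $\sigma=\sqrt{2vt}$, inversion gives
$$
\rho^\pm(t)=\sigma+\tfrac34v_2\sigma^{1/3}+v_3+\big(\tfrac32v_4-\tfrac{33}{32}v_2^2\big)\sigma^{-1/3}+O(\sigma^{-2(1-\kappa)/3}).
$$
Here $v_2\sigma^{1/3}=\xi\ell(t)$. By Lemma \ref{lem:formal}, $v_3=m_0$ and $\frac32v_4-\frac{33}{32}v_2^2=v_2^2m_1/d$. A shift of time by $T$ changes $\rho^\pm$ only by $O(t^{-1/2})$. Therefore
\begin{equation}\label{eq:rho}
\rho^\pm(t-T)=m(t)+O(t^{-(1-\kappa)/3}).
\end{equation}
By \eqref{eq:P}, $|w^\pm-U(x-\rho^\pm)|\leq C\eta=O(t^{-1/3+\kappa/6})$ uniformly in $x$. As $U$ is Lipschitz, \eqref{eq:main1} follows.

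For \eqref{eq:main2} put $\psi(s)=\Psi_0(s)/s$. This function is smooth, is positive on a neighborhood of $[0,\infty)$, and $\psi(0)=1$. For $1\leq z\leq M/\eps$ we have
$$
E=Aze_\gamma\psi(s)(1+O(\eps)),\qquad R=R\,\psi(s)+O(\eps ze_\gamma),\qquad U\geq cze_\gamma .
$$
By \eqref{eq:dec}, $F^\pm=U(z)\psi(\eps z)(1+O(\eps))$ in this range. By \eqref{eq:P} the same is true for $|z|\leq1$, and so it holds for $w^\pm$ in both ranges. The function $\log U$ is Lipschitz, and $\eps=\sigma^{-1/3}(1+O(\eps^2))$. Hence \eqref{eq:rho} allows us to replace $\rho^\pm$ by $m(t)$ and $\eps$ by $\sigma^{-1/3}$, at the cost of a factor $1+O(t^{-1/6})$. It remains to note that $\psi(\sigma^{-1/3}z)$ is the Airy quotient in \eqref{eq:main2}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

To place $w^-$ below the solution we need one more consequence of the representation \eqref{eq:rep}.

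\begin{lem}\label{lem:pos}
For every $x_1\in\R$ we have $\inf_{x\leq x_1}u(1,x)>0$.
\end{lem}

\begin{proof}
By $(H_0)$ there are $x_*$ and $c_*>0$ such that $u_0\geq c_*$ on $(-\infty,x_*]$. In the $n$th particle system, started from $x\leq x_1$, follow at every split the child displaced by $y_2$. Let $X(t)$ be its position. By \eqref{eq:rep},
$$
u_n(1,x)\geq c_*\,\mathbb{P}_x\{X(1)\leq x_*\}.
$$
We construct $X$ from a Poisson process of points $(t,\zeta,\vartheta)$ with intensity ${\rm d}t\,\Pi_n({\rm d}\zeta)\,{\rm d}\vartheta$ on $[0,1]\times\HH\times[0,\sup a]$. At such a point $X$ jumps by $y_2$ if $\vartheta\leq a(X(t-),\zeta)$.

Let $C_1=2\sup a\cdot\int(y_2)_+\dd\Pi$. By Markov's inequality, with probability at least $1/2$ the sum of $(y_2)_+$ over all points is at most $C_1$. On this event $X\leq x_1+C_1$ throughout $[0,1]$.

Choose a closed disc $K\subset(\HH\setminus\R)\cap\{|\zeta|>1\}$ on which $y_2<\min(0,x_*-x_1-C_1)$. Consider the event that some point has $\zeta\in K$ and $\vartheta\leq c_K\alpha(x_1+C_1)$. It is independent of the previous event, and its probability is positive and does not depend on $n$ or $x$. If both events occur, then by $(H_1)$ the jump at that point takes place, and $X(1)\leq x_*$. Letting $n\to\infty$ proves the lemma.
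\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\kappa<1/4$. Let $w^\pm$ be as in Proposition \ref{prop:barriers}. By its part (i) and Proposition \ref{prop:rep}, $u\leq w^+$.

Write $w_0=w^-(0)$. This function is at most $1$ and vanishes on a right half-line. So Lemma \ref{lem:pos} gives $u(1)\geq\mu w_0$ for some $\mu\in(0,1)$. For $\lambda\in(0,1]$,
$$
\cB(\lambda w_0)=\lambda\cB w_0+\lambda(1-\lambda)\cQ w_0\geq c_0\lambda w_0 .
$$
Thus $\mu e^{c_0t}w_0$ is a subsolution as long as $\mu e^{c_0t}\leq1$. It follows that $u(T)\geq w_0$ for $T=1+c_0^{-1}\log(1/\mu)$. One more application of the comparison principle gives
$$
w^-(t-T,x)\leq u(t,x)\leq w^+(t,x),\qquad t\geq T,\quad x\in\R .
$$
Relations \eqref{eq:main1} and \eqref{eq:main2} now follow from Proposition \ref{prop:barriers}(iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aid} E.~A\"{\i}d\'ekon, \emph{Convergence in law of the minimum of a branching random walk}, Ann. Probab. 41 (2013), 1362--1426.

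\bibitem{AAMSW} J.~L.~Albacete, N.~Armesto, J.~G.~Milhano, C.~A.~Salgado and U.~A.~Wiedemann, \emph{Numerical analysis of the Balitsky--Kovchegov equation with running coupling: dependence of the saturation scale on nuclear size and rapidity}, Phys. Rev. D 71 (2005), 014003.

\bibitem{Bal96} I.~Balitsky, \emph{Operator expansion for high-energy scattering}, Nucl. Phys. B 463 (1996), 99.

\bibitem{Bal07} I.~Balitsky, \emph{Quark contribution to the small-$x$ evolution of color dipole}, Phys. Rev. D 75 (2007), 014001.

\bibitem{Beuf} G.~Beuf, \emph{Universal behavior of the gluon saturation scale at high energy including full NLL BFKL effects}, arXiv:1008.0498.

\bibitem{BBM} K.~Bogus, D.~Buraczewski and A.~Marynych, \emph{Self-similar solutions of kinetic-type equations: the boundary case}, Stochastic Process. Appl. 130 (2020), 677--693.

\bibitem{BKM} D.~Buraczewski, K.~Kolesko and M.~Meiners, \emph{Self-similar solutions to kinetic-type evolution equations: beyond the boundary case}, Electron. J. Probab. 26 (2021).

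\bibitem{CC} J.~Carr and A.~Chmaj, \emph{Uniqueness of travelling waves for nonlocal monostable equations}, Proc. Amer. Math. Soc. 132 (2004), 2433--2439.

\bibitem{EvS} U.~Ebert and W.~van Saarloos, \emph{Front propagation into unstable states: universal algebraic convergence towards uniformly translating pulled fronts}, Physica D 146 (2000), 1--99.

\bibitem{Graham} C.~Graham, \emph{The Bramson correction for Fisher--KPP equations with nonlocal diffusion}, arXiv:2005.04524.

\bibitem{GLR} L.~V.~Gribov, E.~M.~Levin and M.~G.~Ryskin, \emph{Semihard processes in QCD}, Phys. Rep. 100 (1983), 1--150.

\bibitem{Iancu} E.~Iancu, \emph{The Colour Glass Condensate}, arXiv:2611.07842.

\bibitem{IIM} E.~Iancu, K.~Itakura and L.~McLerran, \emph{Geometric scaling above the saturation scale}, Nucl. Phys. A 708 (2002), 327--352.

\bibitem{Kov} Yu.~V.~Kovchegov, \emph{Small-$x$ $F_2$ structure function of a nucleus including multiple Pomeron exchanges}, Phys. Rev. D 60 (1999), 034008.

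\bibitem{MZ} P.~Maillard and O.~Zeitouni, \emph{Slowdown in branching Brownian motion with inhomogeneous variance}, Ann. Inst. Henri Poincar\'e Probab. Stat. 52 (2016), 1144--1160.

\bibitem{Mallein} B.~Mallein, \emph{Maximal displacement of a branching random walk in time-inhomogeneous environment}, Stochastic Process. Appl. 125 (2015), 3958--4019.

\bibitem{Mue94} A.~H.~Mueller, \emph{Soft gluons in the infinite-momentum wave function and the BFKL pomeron}, Nucl. Phys. B 415 (1994), 373--385.

\bibitem{Mue03} A.~H.~Mueller, \emph{Nuclear $A$-dependence near the saturation boundary}, Nucl. Phys. A 724 (2003), 223--232.

\bibitem{MT} A.~H.~Mueller and D.~N.~Triantafyllopoulos, \emph{The energy dependence of the saturation momentum}, Nucl. Phys. B 640 (2002), 331--350.

\bibitem{MP} S.~Munier and R.~Peschanski, \emph{Traveling wave fronts and the transition to saturation}, Phys. Rev. D 69 (2004), 034008.

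\bibitem{NRR15} J.~Nolen, J.-M.~Roquejoffre and L.~Ryzhik, \emph{Power-like delay in time inhomogeneous Fisher--KPP equations}, Comm. Partial Differential Equations 40 (2015), 475--505.

\bibitem{NRR19} J.~Nolen, J.-M.~Roquejoffre and L.~Ryzhik, \emph{Refined long time asymptotics for Fisher--KPP fronts}, arXiv:1607.08802.

\bibitem{Widder} D.~V.~Widder, \emph{The Laplace Transform}, Princeton University Press, 1941.

\end{thebibliography}

\end{document}
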